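\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\def\epsilon{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\sP}{\mathsf P}
\newcommand{\sK}{\mathsf K}
\newcommand{\sh}{\mathsf h}
\newcommand{\bz}{\mathbf z}
\newcommand{\bp}{\mathbf p}
\newcommand{\bs}{\mathbf s}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Solitons of Schr\"odinger maps beyond the KdV time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
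Long waves of a Schr\"odinger map, confined by a potential to a Lagrangian submanifold $\cL$ of a K\"ahler manifold, follow for a time $\epsilon^{-3}$ a KdV system attached to a point of $\cL$. We determine what happens afterwards to the solitons of this system, without any symmetry or integrability. On the time scale $\epsilon^{-5}$, a soliton radiates and drags its base point along the gradient flow of the strength $m$ of the KdV nonlinearity, while its momentum varies like $m^{-2/5}$. Near a local maximum of $m$, it converges to an exact travelling wave as time tends to infinity.
\end{abstract}

\maketitle

\begin{quote}
\footnotesize\tableofcontents
\end{quote}

\section{Introduction}

This paper concerns the long time behaviour of Schr\"odinger maps into a K\"ahler manifold, when a potential keeps them close to a Lagrangian submanifold $\cL$. Two regimes are understood for waves of length $\epsilon^{-1}$. On times $\epsilon^{-1}$, Shatah and Zeng \cite{SZ} obtained wave maps into $\cL$. On times $\epsilon^{-3}$, Germain and Rousset \cite{GR} obtained a vector KdV system on the tangent space at a point of $\cL$. Each point of $\cL$ thus carries its own KdV system, and these systems have solitons. Does the Schr\"odinger map have such solitons too? What becomes of them once the KdV approximation expires?

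We show that most of them correspond to no travelling wave. A KdV soliton feels a force directed along $\cL$, and loses momentum by friction although the equation is Hamiltonian. This leads to a third long wave limit, on times $\epsilon^{-5}$, which is an explicit gradient flow on $\cL$. Near the stable equilibria of this flow we follow the solution for all times, and prove that it converges to a true travelling wave.

The KdV limit of the Gross-Pitaevskii equation was justified in \cite{BGSS,CR}; see \cite{ST} for recent work, and \cite{HJ,KL} for recent progress on lattices. Asymptotic stability of solitons is known for scalar KdV equations \cite{PW,MM}, for the Gross-Pitaevskii equation \cite{BGS}, for the easy plane Landau-Lifshitz equation \cite{Bahri}, and for small dark solitons of general scalar Schr\"odinger equations \cite{Berthoumieu}. In the last three cases $\cL$ is a circle and the equation is invariant under its rotations, so that the force vanishes. For coupled KdV systems, orbital stability is studied in \cite{BCK}. To our knowledge, neither the existence nor the stability of travelling waves was known in the generality of \cite{GR}.

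\subsection{The geometric setting}

Let $\mathcal M$ be a K\"ahler manifold with complex structure $i$. We consider maps $\Gamma(s,y)$ from $\R\times\R$ to $\mathcal M$ solving
\begin{equation}\label{SM}
\boxed{\partial_s\Gamma=i\Big(\frac12\nabla_y\partial_y\Gamma-V'(\Gamma)\Big).}
\end{equation}
The energy $E=\int\frac14|\partial_y\Gamma|^2+V(\Gamma)\,dy$ is conserved. We assume that $\cL$ is a compact Lagrangian submanifold, that $V\ge0$ is smooth, and that for $p\in\cL$ and $n$ normal to $\cL$ at $p$,
\begin{equation}\tag{H1}\label{H1}
V(\exp_pn)=\lambda|n|^2+V_1(p)(n,n,n)+O(|n|^4),\qquad\lambda>0.
\end{equation}
This is the setting of \cite{GR}, without the first order term called $B$ there. Rescaling $s$ and $y$, we take $\lambda=\frac14$; the speed of sound is then $\frac12$. With $\operatorname{II}^\perp$ the second fundamental form of $\cL$ in $\mathcal M$, define a cubic form on $T_p\cL$ by
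\begin{equation}\label{Phi}
\Phi_p(z)=\tfrac12\langle\operatorname{II}^\perp(z,z),iz\rangle-2V_1(p)(iz,iz,iz).
\end{equation}
Let $\cQ_p$ be the symmetric bilinear map such that $\cQ_p(z_1,z_2)\cdot z_3$ is the polarization of $\Phi_p$.

Near $\cL$ we use Darboux coordinates $(p,N)$, with $p\in\cL$ and $N\in T_p\cL$, which agree to first order with $\exp_p(iN)$. We also embed $\cL$ isometrically in some $\R^D$, so that all tangent vectors belong to $\R^D$. A \emph{solution} will always be a global solution of small energy with $N,\partial_yp\in C(\R,H^\infty)$. Its momentum $\mathcal P=-\int N\cdot\partial_yp\,dy$ is conserved. Only norms at the level of the energy enter our estimates.

\subsection{The KdV scaling and its solitons}

To follow a wave moving to the right, set
\begin{equation}\label{scaling}
t=\frac{\epsilon^3s}4,\quad x=\epsilon\Big(\frac s2-y\Big),\quad N=\epsilon^2\eta,\quad p_x=\epsilon v,\quad u=\frac{\eta+v}2,\quad q=\frac{v-\eta}\epsilon.
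\end{equation}
Here $u$ is the main wave and $q$ is the wave going in the opposite direction. The conserved quantities become
$$P=\epsilon^{-3}\mathcal P=\int\eta\cdot v\,dx,\qquad\cK=\epsilon^{-5}(4E-2\mathcal P).$$
In these variables, the limit found in \cite{GR} near a point $p$ reads
\begin{equation}\label{KdV}
u_t+u_{xxx}+3\partial_x\cQ_p(u,u)=0.
\end{equation}
Our second assumption selects a family of solitons of \eqref{KdV}:
\begin{equation}\tag{H2}\label{H2}
\begin{split}
&\bz\text{ is a smooth unit vector field on an open set }\mathcal O\subset\cL,\ \ m(p):=\Phi_p(\bz(p))>0,\\
&\text{and }\bz(p)\text{ is a nondegenerate local maximum of }\Phi_p\text{ on the unit sphere.}
\end{split}
\end{equation}
When $\cL$ is a curve, this only asks that \eqref{KdV} be nonlinear. The soliton of speed $\sigma>0$ is
$$Q_{p,\sigma}(x)=\frac{\sigma}{2m(p)}\sech^2\Big(\frac{\sqrt\sigma\,x}2\Big)\bz(p).$$
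Its momentum and its energy are
\begin{equation}\label{PK}
\sP(p,\sigma)=\int|Q|^2=\frac{2\sigma^{3/2}}{3m^2},\qquad\sK(p,\sigma)=\int|Q'|^2-2\Phi_p(Q)=-\frac{2\sigma^{5/2}}{5m^2}.
\end{equation}
We measure the distance from the initial data to a soliton by
$$d_0(p_*,\sigma_*)=\|\eta(0)-Q_{p_*,\sigma_*}\|_{H^1}+\|q(0)\|_{L^2}+|p(0,0)-p_*|.$$

\subsection{The drift law}

The slow variables are $\tau=\epsilon^2t=\epsilon^5s/4$ and $\bar x=\epsilon^2x$. The limit system is
\begin{equation}\label{ODE}
\boxed{\frac{d\gamma}{d\tau}=\frac4{15}\,\sigma^{5/2}\,\frac{\nabla m}{m^3}(\gamma),\qquad\sigma(\tau)=\sigma(0)\Big(\frac{m(\gamma(\tau))}{m(\gamma(0))}\Big)^{16/15}.}
\end{equation}
Given a solution, let $\bar X(\tau)=\int_0^\tau\sigma$, and let $\bp(\tau,\cdot)$ be the trace that it leaves behind:
$$\bp(\tau,\bar x)=\gamma(0)+\int_0^\tau\mathbf 1_{\{\bar X(\tau')<\bar x\}}\,\dot\gamma(\tau')\,d\tau'.$$

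\begin{thm}[Drift law]\label{drift}
Assume \eqref{H1} and \eqref{H2}. Let $(\gamma,\sigma)$ solve \eqref{ODE} on $[0,T]$, with $\gamma$ in $\mathcal O$. Consider solutions of \eqref{SM} such that $d_0(\gamma(0),\sigma(0))\to0$ as $\epsilon\to0$. Then there are positions $X(t)$ such that, uniformly for $\tau=\epsilon^2t\in[0,T]$ and with $Q=Q_{\gamma(\tau),\sigma(\tau)}(\cdot-X(t))$,
\begin{gather*}
\|\partial_x(\eta-Q)\|_{L^2}+\big\|\eta-Q-\epsilon(\partial_{\bar x}\bp)(\tau,\epsilon^2\cdot)\big\|_{L^2}\to0,\\
\epsilon^2X(t)-\bar X(\tau)\to0,\qquad\|q(t)\|_{L^2}^2-\int_0^\tau|\dot\gamma|^2\to0.
\end{gather*}
Moreover $p(\epsilon^{-2}\tau,\epsilon^{-2}\bar x)\to\bp(\tau,\bar x)$ uniformly for $\tau\in[0,T]$ and bounded $\bar x$.
\end{thm}

The base point therefore climbs the gradient of $m$, and travels a distance of order one on $\cL$. By \eqref{PK}, the soliton keeps the fraction
$$\Big(\frac{m(\gamma(0))}{m(\gamma(\tau))}\Big)^{2/5}$$
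of its momentum, whatever the manifold and the potential. If $\nabla m(p)\ne0$, the lifespan of the KdV soliton $Q_{p,\sigma}$, modulo translations, is exactly of order $\epsilon^{-5}$. In particular, no family of travelling waves converges to it.

Let us derive \eqref{ODE} formally. Viewed as a function of $(p,\sP)$, the energy $\sK$ has derivatives $-F_0$ and $-\sigma$, where
\begin{equation}\label{force}
F_0=2\int(\nabla\Phi)_p(Q)\,dx=\frac8{15}\sigma^{5/2}\frac{\nabla m}{m^3}.
\end{equation}
At large scales, $p$ solves a wave equation with the moving point source $F_0$, which emits two waves. One of them is fast in our frame; it displaces the base point at velocity $F_0/2$. The other is a shelf of slope $\partial_{\bar x}\bp=\dot\gamma/\sigma$, which stays where it was deposited and keeps some momentum. Hence
\begin{equation}\label{balance}
\dot\gamma=\frac{F_0}2,\qquad\frac{d\sP}{d\tau}=-\frac{|\dot\gamma|^2}\sigma,\qquad\frac{d\sK}{d\tau}=-|\dot\gamma|^2.
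\end{equation}
A direct computation from \eqref{PK} shows that \eqref{ODE} is equivalent to \eqref{balance}. This friction is the one of Lamb's oscillator attached to a string \cite{Lamb}. Shelves are familiar for KdV solitons in a prescribed slowly varying medium \cite{KN,Munoz}; here the soliton creates the variation of the medium itself.

The radiation carries a fixed fraction of $P$ and $\cK$, so the proof cannot rest on orbital stability. We argue as follows.
\begin{itemize}
\item We transport $q$ along its characteristics, in a parallel frame. This determines $p$ at large scales, and bounds from below the energy of both emitted waves.
\item Errors which are linear in the remainder have quadratic time averages.
\item The conservation of $P$ and $\cK$ then leaves no room for any other radiation. Gronwall's lemma closes the argument, as in the relative entropy method \cite{Dafermos}.
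\end{itemize}

\subsection{Convergence to a travelling wave}

Our second result holds for fixed $\epsilon$ and for all times. A compact set $\Sigma\subset\mathcal O$ is a \emph{summit} if $m$ is constant on $\Sigma$, and strictly smaller on the rest of a neighbourhood of $\Sigma$ in $\cL$. A strict local maximum is a summit, and so is $\cL$ itself if $\mathcal O=\cL$ and $m$ is constant.

\begin{thm}[Asymptotic stability]\label{stab}
Assume \eqref{H1} and \eqref{H2}. Let $\Sigma$ be a summit and $\sigma_*>0$. There is $\delta>0$ such that the following holds if $\epsilon\le\delta$ and $d_0(p_*,\sigma_*)\le\delta$ for some $p_*\in\Sigma$.

There are positions $X(t)$ and a compact set $\mathcal W$ of nonconstant exact travelling waves of \eqref{SM}, all with the same momentum, such that $(p,\eta)(t,X(t)+\cdot)$ approaches $\mathcal W$ as $t\to+\infty$. The convergence is locally uniform in $x$, and weak in $L^2$ for $(\eta,\eta_x,v)$.

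If $\Sigma=\{p_*\}$ is a nondegenerate maximum of $m$, then $\mathcal W$ is a single travelling wave, and $X(t)/t$ tends to its speed.
\end{thm}

The number $\delta$ does not depend on $\epsilon$. Thus both theorems apply to the solitons launched in a fixed neighbourhood of $p_*$. For the global maximum, closeness to a soliton can be read off the conserved quantities.

\begin{cor}\label{ground}
Assume \eqref{H1}, and that the maximum $m_*>0$ of $\Phi$ on the unit tangent bundle of $\cL$ is attained only at nondegenerate critical points. There is $\delta>0$ such that every solution with
$$0<\mathcal P\le\delta,\qquad E\le\frac{\mathcal P}2-\frac{1-\delta}{10}\Big(\frac32\Big)^{5/3}m_*^{4/3}\,\mathcal P^{5/3}$$
converges to a single nonconstant travelling wave, in the sense of Theorem \ref{stab}.
\end{cor}

Since $V_1$ can be perturbed freely, the hypothesis on $\Phi$ holds for an open and dense set of potentials. The constant in front of $\mathcal P^{5/3}$ is the one given by the soliton, and the proof shows that it is asymptotically optimal.

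To prove Theorem \ref{stab}, we construct profiles which are travelling waves up to a force $f$. We then show that $f$ and the local norm of the remainder are square integrable in time. The compactness scheme and the local momentum estimate go back to \cite{MM,BGS}. The new points are the force, the moving base point and the directions transverse to $\bz$.

For a soliton launched far from a summit, we prove Theorem \ref{drift} for every $T$, but we do not claim convergence as $t\to\infty$. The shelf is then large, and our estimates do not prevent it from eventually forming a faster soliton.

\subsection{Organization of the article}
\begin{itemize}
\item Section \ref{sec:ex} gives examples.
\item Section \ref{sec:prelim} sets up the hydrodynamical form of \eqref{SM}.
\item Theorem \ref{drift} is proved in Section \ref{sec:drift}.
\item Theorem \ref{stab} and Corollary \ref{ground} are proved in Section \ref{sec:stab}.
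\item Section \ref{sec:lin} contains a rigidity lemma for the linearization of \eqref{KdV}.
\end{itemize}

\section{Examples}\label{sec:ex}

\subsection{A Gross-Pitaevskii equation with a noncircular vacuum}
Let $\mathcal M=\mathbb C$, let $\cL$ be a closed curve with positive curvature, and let $V=\frac14\operatorname{dist}(\cdot,\cL)^2$ near $\cL$. Then $m$ is half the curvature. If $\cL$ is a noncircular ellipse, the base point of a dark soliton migrates towards an end of the major axis, unless it starts at an end of the minor axis. The two ends of the major axis carry asymptotically stable travelling waves.

\subsection{A ferromagnetic chain}
Let $\mathcal M=\mathbb S^2$ and $V=\frac14\Gamma_3^2+\kappa\Gamma_1\Gamma_3^3$ with $0<|\kappa|<\frac14$. The vacuum is the equator, with longitude $\theta$, and $m=2|\kappa\cos\theta|$. Although all points of the equator have zero energy, solitons turn the magnetization towards $\theta=0$ or $\theta=\pi$.

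\subsection{Coupled Gross-Pitaevskii equations}
In the example of \cite{GR} where $\mathcal M=\mathbb C^d$ and $V$ depends only on $|\Gamma_1|,\dots,|\Gamma_d|$, the vacuum is a torus and $\Phi_p$ does not depend on $p$. There is no drift. Theorem \ref{stab} applies with $\Sigma=\cL$ to each positive nondegenerate local maximum of $\Phi$, and gives the asymptotic stability of the corresponding family of vector dark solitons.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Constants in $\lesssim$ and $O(\cdot)$ do not depend on $\epsilon$, and $O_Z(A)$ denotes a function with norm $O(A)$ in the space $Z$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2(\R)$. We fix a smooth even $\phi\ge0$, supported in $[-1,1]$ and of integral one, and put $\phi_\ell=\ell^{-1}\phi(\cdot/\ell)$.

Let $\pi$ be the nearest point projection on $\cL\subset\R^D$. Let $\Pi=\Pi_p$ be the orthogonal projector on $T_p\cL$, let $\Pi^\perp=I-\Pi$, and let $\sh$ be the second fundamental form of $\cL$ in $\R^D$. Tensors on $\cL$ act on vectors of $\R^D$ through their tangential parts. They are extended to $p\in\R^D$ as compactly supported functions which depend only on $\pi(p)$ near $\cL$.

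\subsection{Darboux coordinates}
The form $S(z_1,z_2,z_3)=\langle\operatorname{II}^\perp(z_1,z_2),iz_3\rangle$ is symmetric. In parallel frames, the differential of $(p,N')\mapsto\exp_p(iN')$ is
$$(Y,Z)\mapsto Y-S(N',Y,\cdot)+iZ+O(|N'|^2),$$
see \cite[Section 5.1]{GR}. Up to sign and to $O(|N'|^2)$, the K\"ahler form is therefore $d(N\cdot dp)$, with $N=N'-\frac12S(N',N',\cdot)$. The Moser-Weinstein argument \cite{AWeinstein} makes this exact after a change of coordinates of size $O(|N|^3)$. These are our coordinates. In them,
$$|\Gamma_y|^2+4V=|p_y|^2+|\nabla_yN|^2+|N|^2+G_p(N,p_y,\nabla_yN).$$
Here $G$ is a function of $(p,N)$ of size $O(|N|^3)$, plus a quadratic form in $(p_y,\nabla_yN)$ with coefficients $O(|N|)$. Its cubic part is
$$-2S(N,p_y,p_y)+2S(N,\nabla_yN,\nabla_yN)+S(N,N,N)+4V_1(iN,iN,iN),$$
which equals $-2\Phi_p(N)$ when $p_y=-N$ and $\nabla_yN=0$.

\subsection{The hydrodynamical system}
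For $(p,\eta,v,\xi)\in\R^{4D}$, set $\hat\xi=\Pi(\xi+\epsilon D\Pi(\Pi v)\eta)$ and
$$k=\epsilon^{-2}|v-\eta|^2+|\hat\xi|^2+\epsilon^{-6}G_p(\epsilon^2\Pi\eta,\epsilon^2\Pi v,\epsilon^3\hat\xi).$$
If $p$ takes values in $\cL$, $p_x=\epsilon v$ and $\xi=\eta_x$, then $\hat\xi=\nabla_x(\Pi\eta)$. Thus $\cK=\int k\,dx$. We can write
\begin{equation}\label{k}
k=|q|^2+|\Pi\xi|^2+g,\qquad g=g_0(p,\eta,v)+\epsilon g_1(\epsilon,p,\eta,v,\xi),\qquad g_0(p,\eta,\eta)=-2\Phi_p(\eta).
\end{equation}
Both $g_0$ and $g_1$ are polynomials of degree at most two in $(v,\xi)$, with smooth coefficients. They vanish when $\eta=0$, and to third order at $(\eta,v,\xi)=0$.

Our extension makes $k_p$, $k_v$ and $\cK_\eta:=k_\eta-\partial_xk_\xi$ tangent to $\cL$ along solutions. Hamilton's equations for $\cK$, restricted to $T\cL$, are then
\begin{equation}\label{hydro}
p_t=\epsilon\cK_\eta,\qquad v_t=\partial_x\cK_\eta,\qquad\eta_t=\partial_xk_v-\epsilon k_p+n.
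\end{equation}
The multiplier $n$ is normal to $\cL$. Taking the normal part of the last equation gives
\begin{equation}\label{n}
n=\epsilon\,\sh(\cK_\eta,\eta)-\epsilon\,\sh(v,k_v)=n_1+\epsilon\,\partial_xn_2,\qquad n_2=-\sh(k_\xi,\eta).
\end{equation}
Here $n_1$ and $n_2$ are polynomials in $(q,v,\eta_x)$, of degrees at most two and one. Their coefficients are smooth in $(\epsilon,p,\eta)$, and they vanish to second order at $(\eta,q,v,\eta_x)=0$. With $a=g_\eta-\partial_xk_\xi$, which is tangent, we get
\begin{gather}
p_t=-2q+\epsilon a,\qquad u_t=\tfrac12\partial_x(a+g_v)+\tfrac12(n-\epsilon k_p),\label{pu}\\
q_t+4\epsilon^{-2}q_x=\epsilon^{-1}\partial_x(a-g_v)+k_p-\epsilon^{-1}n.\label{q}
\end{gather}

\subsection{Uniform bounds}
All the solutions considered below have $E\lesssim\epsilon^3$ and $\cK\lesssim1$. The first bound gives $\|\eta\|\lesssim1$ and $\epsilon^2\|\eta\|_\infty\lesssim\epsilon^{3/2}$. Hence $\cK\ge\frac12(\|q\|^2+\|\nabla_x\eta\|^2)-C\int|\eta|^3$, and the Gagliardo-Nirenberg inequality gives, for all times,
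\begin{equation}\label{apriori}
\|\eta\|_{H^1}+\|q\|+\|v\|\lesssim1.
\end{equation}
Since $\Pi^\perp\eta_x=\epsilon\,\sh(v,\eta)$, it follows that
\begin{equation}\label{sizes}
\begin{gathered}
a=-2\eta_{xx}+\partial_\eta g_0+O_{L^1}(\epsilon)+\partial_xO_{L^1\cap L^2}(\epsilon),\qquad g_v=\partial_vg_0+O_{L^1}(\epsilon),\\
-k_p=2(\nabla\Phi)_p(\eta)+O_{L^1}(\epsilon),\qquad n_1=O_{L^1}(1),\qquad n_2=O_{L^1\cap L^2}(1).
\end{gathered}
\end{equation}

Smooth data of small energy do give global solutions. Local existence is classical \cite{DW,GR}, and the argument of \cite{CSU,RRS} is not affected by the potential. Indeed, in a unitary frame parallel in $y$, the derivative $\psi=\Gamma_y$ solves $\psi_s+A\psi=\frac i2\psi_{yy}-iV''\psi$, with $|A|\lesssim|\psi|^2+\int(|\psi|^3+|V'||\psi|)\,dy$. Strichartz estimates bound $\psi$ in $L^4_sL^\infty_y$ on time intervals depending only on $E$, and energy estimates then control all higher norms.

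\subsection{The linearized operator}
For $Q=Q_{\gamma,\sigma}$, let
$$Lw=-w_{xx}+\sigma w-6\cQ_\gamma(Q,w).$$
By \eqref{H2}, $\cQ_\gamma(\bz,\bz)=m\bz$, and the eigenvalues of $m^{-1}\cQ_\gamma(\bz,\cdot)$ on $\bz^\perp$ are smaller than $\frac12$. So $L$ is a direct sum of the scalar operators
\begin{equation}\label{Lnu}
L_\nu=-\partial_x^2+\sigma-3\nu\sigma\sech^2(\sqrt\sigma\,x/2),
\end{equation}
with $\nu=1$ in the direction $\bz$ and $\nu<\frac12$ in the other directions. The ground state energy of $L_{1/2}$ is zero, so $L_\nu$ is coercive for $\nu<\frac12$. The operator $L_1$ is the usual one for KdV \cite{MWeinstein}. Thus $\ker L=\R Q'$, $L\partial_\sigma Q=-Q$, and
\begin{equation}\label{coercive}
\langle Lw,w\rangle\ge c\|w\|_{H^1}^2-C\langle w,Q\rangle^2-C\langle w,Q'\rangle^2.
\end{equation}
Suppose that $\eta(X+\cdot)=Q+\tilde\eta$. By \eqref{apriori}, $|p(X+x)-p(X)|\lesssim\epsilon|x|^{1/2}$. Expanding \eqref{k} and using the equation of $Q$, we find
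\begin{equation}\label{expand}
\begin{aligned}
P&=\sP(\gamma,\sigma)+2\langle Q,\tilde\eta\rangle+\|\tilde\eta\|^2+O(\epsilon),\\
\cK+\sigma P&=(\sK+\sigma\sP)(\gamma,\sigma)+\|q\|^2+\langle L\tilde\eta,\tilde\eta\rangle+O\big(\|\tilde\eta\|_{L^3}^3+|p(X)-\gamma|+\epsilon\big).
\end{aligned}
\end{equation}

\section{The drift law}\label{sec:drift}

\subsection{Plan of the estimates}
In this section $\gamma$, $\sigma$, $\bar X$, $Q$ and $L$ are those given by \eqref{ODE} at time $\tau=\epsilon^2t$, and $\dot\gamma=d\gamma/d\tau$. The symbol $o(1)$ denotes a quantity tending to zero with $\epsilon$, uniformly in time. Fix $R>\bar X(T)+2$ and the intermediate length
$$\ell=\epsilon^{-6/5}.$$
Regard $\bp$ as a function of $(t,x)$, and define the smoothed shelf $\bs=\epsilon^{-1}\partial_x(\phi_\ell*\bp)$. Since $\partial_{\bar x}\bp$ has bounded variation,
\begin{equation}\label{shelf}
\|\bs\|_\infty+\|\bs_x\|_{L^1}\lesssim\epsilon,\qquad\|\bs_x\|=o(1),\qquad\|\bs\|^2=\int_0^\tau\frac{|\dot\gamma|^2}\sigma+o(1).
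\end{equation}
Define $X(t)$ by $\langle u,Q'(\cdot-X)\rangle=0$, and set
$$w=(\eta-\bs)(X+\cdot)-Q,\qquad\tilde u=u(X+\cdot)-Q,$$
$$\cE(t)=\sup_{[0,t]}\Big(\|w\|_{H^1}^2+|\langle w,Q\rangle|+|\epsilon^2X-\bar X|+\sup_{|\bar x|\le R}|p-\bp|\Big).$$
Note that $\cE$ is quadratic in the size of $w$. The assumption on the data gives $\cE(0)=o(1)$. We work on an interval where $\cE\le\delta_0$, for a small constant $\delta_0$; there $X$ is well defined by the implicit function theorem. We have
\begin{equation}\label{boot}
\begin{gathered}
\|\tilde u\|_{L^2(e^{-c|x|}dx)}^2+\|\eta(X+\cdot)-Q\|_{L^3}^3\lesssim\cE+o(1)\quad\text{for each fixed }c>0,\\
|p-\gamma|\lesssim\cE+o(1)\quad\text{for }X-2\ell\le x\le R\epsilon^{-2}.
\end{gathered}
\end{equation}
We write $\cJ(t)$ for any quantity of the form $\epsilon^2\int_0^t\cE\,dt'+o(1)$. Our goal is $\cE\lesssim\cJ$.

The force on the soliton, including its linear correction, is
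$$F(t)=2\int(\nabla\Phi)_\gamma(Q,Q,Q+3\tilde u)\,dx=2\dot\gamma+F_1(t)\in T_\gamma\cL.$$

\subsection{Time averages near the soliton}

\begin{lem}\label{average}
We have $|\dot X-\sigma|\lesssim\cE^{1/2}+o(1)$, and $F$ is bounded and Lipschitz in $t$. Moreover
$$|\epsilon^2X(t)-\bar X(\tau)|+\Big|\epsilon^2\int_0^tF_1\,dt'\Big|+\Big|\epsilon^2\int_0^t\dot\gamma\cdot F_1\,dt'\Big|\lesssim\cJ(t).$$
\end{lem}

\begin{proof}
Let $\zeta(\tau,x)\in T_{\gamma(\tau)}\cL$ be smooth and, with its derivatives, exponentially decaying in $x$. Let $Z$ be a primitive of $\zeta$ in $x$, smoothly cut off at $|x|\sim\ell$ if it does not decay. We test the equation \eqref{pu} for $u$ against $Z(\cdot-X)$.

The cutoff and $\partial_\tau Z$ contribute $O(\ell^{-1/2}(1+|\dot X|)+\epsilon^2\ell^{1/2})$. Since $n$ is normal, $n\cdot Z=n\cdot\Pi_p^\perp Z$, and this contributes $O(\cE)+o(1)$ by \eqref{sizes} and \eqref{boot}. By \eqref{sizes}, $\frac12(a+g_v)$ may be replaced by $-u_{xx}-3\cQ_\gamma(u,u)$ with the same error. We obtain
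\begin{equation}\label{tested}
\frac d{dt}\langle Z,u(X+\cdot)\rangle=-\langle L\zeta,\tilde u\rangle-(\dot X-\sigma)\langle\zeta,Q+\tilde u\rangle+O(\cE)+o(1)(1+|\dot X|).
\end{equation}
For $Z=Q'$ the left side vanishes, which gives the bound on $\dot X-\sigma$. For other decaying $Z$, \eqref{tested} shows that $\langle Z,\tilde u\rangle$ is Lipschitz. Hence so is $F$.

In general $|\langle Z,u(X+\cdot)\rangle|\lesssim\ell^{1/2}$. Integrating \eqref{tested}, we get
\begin{equation}\label{avg}
\Big|\epsilon^2\int_0^t\langle L\zeta,\tilde u\rangle+(\dot X-\sigma)\langle\zeta,Q\rangle\,dt'\Big|\lesssim\cJ(t).
\end{equation}
Take $\zeta=h(\tau)\partial_\sigma Q/\langle\partial_\sigma Q,Q\rangle$ with $h$ smooth. Then $\langle L\zeta,\tilde u\rangle$ is a bounded multiple of $\langle Q,\tilde u\rangle=O(\cE)+o(1)$. Hence $|\epsilon^2\int_0^th(\dot X-\sigma)|\lesssim\cJ$, and $h=1$ gives the bound on $X$.

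Finally, $\dot\gamma\cdot F_1$ and the components of $F_1$ have the form $\langle\Xi,\tilde u\rangle$ with $\Xi$ even, tangent and exponentially decaying. As $L$ is invertible on even functions, we conclude by taking $\zeta=L^{-1}\Xi$ in \eqref{avg}.
\end{proof}

\subsection{Transport of the opposite wave}
The curve $p(t,\cdot)$ is too rough for its parallel frames to be controlled in time. We use instead $\check p=\pi(\phi_\epsilon*p)$. By \eqref{pu}, \eqref{apriori} and \eqref{sizes},
\begin{equation}\label{check}
|p-\check p|\lesssim\epsilon^{3/2},\quad\|\check p_x\|\lesssim\epsilon,\quad\|\check p_x\|_\infty\lesssim\epsilon^{1/2},\quad\|\check p_{xx}\|+\|\check p_t\|\lesssim1.
\end{equation}
Let $(e_j)$ be a smooth orthonormal frame of $T_{\check p}\cL$, parallel in $x$. Put $q^j=q\cdot e_j$ and
$$r=\epsilon^{-2}\sum_j(\phi_\ell*q^j)\,e_j.$$

\begin{lem}\label{transport}
With covariant derivatives taken along $\check p$,
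$$\nabla_xr+\frac{\epsilon^2}4\nabla_tr=-\frac14\phi_\ell(x-X)\,\Pi_{\check p}F+h,$$
where $\|h(t)\|_{L^1(|x|\le C\epsilon^{-4})}\lesssim\cE(t)+o(1)$ for each fixed $C$.
\end{lem}

\begin{proof}
\underline{Step 1: the equation in the frame.}
Write $\nabla_te_j=\sum_iA_{ji}e_i$. The matrix $A$ is skew symmetric, and $A_x$ is the curvature of $\cL$ on $(\check p_x,\check p_t)$. So $\|A_x\|_{L^1}\lesssim\epsilon$. With $b=a-g_v$, equation \eqref{q} gives
$$q^j_t+4\epsilon^{-2}q^j_x=q\cdot\partial_te_j+4\epsilon^{-2}q\cdot\partial_xe_j+k_p\cdot e_j+\epsilon^{-1}(b_x-n)\cdot e_j.$$
The vectors $q$ and $b$ are tangent at $p$, while $\partial_xe_j$ is normal at $\check p$. Similarly $n$ is normal at $p$, while $e_j$ is tangent at $\check p$. We therefore introduce $\zeta_1=\Pi_p\partial_xe_j$ and $\zeta_2=\Pi_p^\perp e_j$. By \eqref{check},
$$\|\zeta_1\|\lesssim\epsilon^{5/2},\quad\|\zeta_1\|_\infty\lesssim\epsilon^2,\quad\|\partial_x\zeta_1\|\lesssim\epsilon^{3/2},\quad\|\zeta_2\|_\infty\lesssim\epsilon^{3/2},\quad\|\partial_x\zeta_2\|\lesssim\epsilon.$$
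Together with \eqref{sizes}, this yields
\begin{align*}
q\cdot\partial_te_j&=(Aq)^j+O_{L^1}(\epsilon^{3/2}),\\
q\cdot\partial_xe_j=q\cdot\zeta_1&=O_{L^1}(\epsilon^{5/2}),\\
n\cdot e_j=n\cdot\zeta_2&=O_{L^1}(\epsilon^{3/2})+\partial_xO_{L^1}(1),\\
b_x\cdot e_j=\partial_x(b\cdot e_j)-b\cdot\zeta_1&=-2\partial_x^3(\eta\cdot e_j)+O_{L^1}(\epsilon^{3/2})+\partial_xO_{L^1}(1)+\partial_x^2O_{L^1}(1).
\end{align*}

\step{Step 2: mollification.}
We convolve the equation with $\phi_\ell$. In $L^1(|x|\le C\epsilon^{-4})$, the third derivative contributes $O((\epsilon\ell)^{-3})$ and the other errors contribute $O(\epsilon^{1/2}+(\epsilon\ell)^{-1})$. The commutator satisfies
$$\|\phi_\ell*(Aq)-A\,\phi_\ell*q\|_{L^1}\lesssim\ell\,\|A_x\|_{L^1}\,\ell^{-1/2}\|q\|\lesssim\epsilon\ell^{1/2}.$$
All these quantities are $o(1)$. Finally, by \eqref{sizes} and \eqref{boot},
$$-k_p=2(\nabla\Phi)_\gamma(Q,Q,Q+3\tilde u)(\cdot-X)+O_{L^1}(\cE+o(1)).$$
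The main term is exponentially concentrated at $X$ and has integral $F$. The frame varies by $O(\epsilon\ell^{1/2})$ over a length $\ell$. Hence $-\phi_\ell*(k_p\cdot e_j)=\phi_\ell(\cdot-X)F\cdot e_j+O_{L^1}(\cE+o(1))$.
\end{proof}

\begin{prop}\label{waves}
At every time $t_1=\epsilon^{-2}\tau_1$ of the bootstrap interval,
$$\sup_{|\bar x|\le R}|p-\bp|\lesssim\cJ(t_1),\qquad\|q\|^2\ge\int_0^{\tau_1}|\dot\gamma|^2-C\cJ(t_1).$$
\end{prop}

\begin{proof}
\underline{Step 1: integration along characteristics.}
For $R\le t'\le t_1-R$, consider the line
$$t=t'+\frac{\epsilon^2}4(x-X(t')),\qquad0\le t\le t_1.$$
It meets the soliton at time $t'$, and crosses the strip $|\bar x|\le R$ within the time interval $[t'-R,t'+R]$. The map $(t',x)\mapsto(t,x)$ has Jacobian $1+O(\epsilon^2)$.

Let $H(x)=\int_{-\infty}^x\phi_\ell$. Along the line, and up to $\bar x=R$, consider the tangent field
$$r+\tfrac14H(x-X(t))\,\Pi_{\check p}F(t').$$
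By Lemma \ref{transport}, its covariant derivative with respect to $x$ is bounded by a constant times
$$|h|+o(1)\,\phi_\ell(x-X)+\mathbf 1_{\{X-\ell\le x\le R\epsilon^{-2}\}}\,|\check p-\gamma(\epsilon^2t')|\,\big(|\check p_x|+\epsilon^2|\check p_t|\big).$$
We used that $F$ is Lipschitz, that the line crosses the support of $\phi_\ell(\cdot-X)$ in a time $O(\epsilon^2\ell)$, and that $F(t')$ is tangent at $\gamma(\epsilon^2t')$. At fixed $t$, this expression is $O(\cE)+o(1)$ in $L^1_x$, by \eqref{boot} and \eqref{check}.

At $t=0$ the field equals $r$. Its integral over the starting points, for the measure $\epsilon^2dt'$, is at most
$$C\epsilon^2\|q(0)\|_{L^1(|x|\le C\epsilon^{-4})}\lesssim\|q(0)\|=o(1).$$
Beyond $\bar x=R$, the derivative of $|r|$ along the line is at most $|h|$. By Fubini's theorem and \eqref{boot}, there is thus a function $\varrho(t')\ge0$, with $\epsilon^2\int\varrho\,dt'\lesssim\cJ(t_1)$, such that on the line of label $t'$
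\begin{equation}\label{line}
\big|r+\tfrac14H(x-X)F(t')\big|\le\varrho(t')\ \text{ if }|\bar x|\le R,\qquad|r|\ge\tfrac14|F(t')|-\varrho(t')\ \text{ if }\bar x\ge R.
\end{equation}

\step{Step 2: the energy of $q$.}
At time $t_1$, the line is at $x=X(t')+4\epsilon^{-2}(t_1-t')$. Since $F$ is bounded, \eqref{line} gives
$$\|q(t_1)\|^2\ge\epsilon^4\|r(t_1)\|^2\ge\frac{\epsilon^2}4\int_0^{t_1}|F|^2\,dt'-C\cJ(t_1).$$
Now $\frac14|F|^2\ge|\dot\gamma|^2+\dot\gamma\cdot F_1$, and Lemma \ref{average} gives the second assertion.

\step{Step 3: the velocity of the base point.}
Let $\bar p=\pi(\phi_\ell*p)$, so that $|\bar p-p|\lesssim\epsilon\ell^{1/2}$ and
$$\bar p_t=D\pi(\phi_\ell*p)\,\big(-2\phi_\ell*q+\epsilon\,\phi_\ell*a\big).$$
By \eqref{sizes}, $\epsilon\,\phi_\ell*a$ is $O(\epsilon+\ell^{-1})$ in $L^1(|x|\le R\epsilon^{-2})$.

Put $\omega(x)=\epsilon\int_{|x'-x|\le2\ell}|v|$. Then $\|\omega\|_\infty\lesssim\epsilon\ell^{1/2}$ and $\|\omega\|\lesssim\epsilon\ell$. For $|x'-x|\le\ell$, the difference $e_j(x')-e_j(x)$ is the sum of a vector of size $O(\omega)$ which is normal at $\check p(x)$, and of a vector of size $O(\omega^2)$. Moreover $D\pi(\phi_\ell*p)=\Pi_{\check p}+O(\omega)$ and $q=\sum q^je_j+O(\epsilon^{3/2}|q|)$. Therefore
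$$D\pi(\phi_\ell*p)\,\phi_\ell*q=\epsilon^2(I+O(\omega))\,r+O\big((\omega^2+\epsilon^{3/2})\,\phi_\ell*|q|\big).$$
The last term is $O(\epsilon^2\ell^{3/2}+\epsilon^{1/2})=o(1)$ in $L^1(|x|\le R\epsilon^{-2})$. In slow variables, this says
$$\partial_\tau\bar p=-2(I+o(1))\,r+o(1)\quad\text{in }L^1(-R,R).$$

\step{Step 4: conclusion.}
We integrate in $\tau$ and use \eqref{line}. The points not covered by our lines lie in time intervals of length $O(1)$ in $t$. They contribute $O(\epsilon)$ in $L^1_{\bar x}$, since $\|r\|_{L^1(|\bar x|\le R,\,d\bar x)}\lesssim\epsilon^{-1}$. We find
$$\bar p(t_1,\cdot)=\gamma(0)+\frac{\epsilon^2}2\int_0^{t_1}\mathbf 1_{\{\epsilon^2X(t')<\bar x\}}F(t')\,dt'+O_{L^\infty}(\cJ)+O_{L^1(-R,R)}(o(1)).$$
As $X$ is increasing, the domain of integration is an interval starting at $0$. Lemma \ref{average} lets us replace $F$ by $2\dot\gamma$, and then $\epsilon^2X$ by $\bar X$, with an error $O(\cJ)$. The main term becomes $\bp$. Finally, $p$ and $\bp$ are uniformly H\"older continuous in $\bar x$ by \eqref{apriori}, so the $L^1$ error can be replaced by a uniform one.
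\end{proof}

\subsection{Proof of Theorem \ref{drift}}
By \eqref{shelf} and Proposition \ref{waves},
$$\langle w(\cdot-X),\bs\rangle=\langle v-\bs,\bs\rangle+o(1)=-\epsilon^{-1}\langle p-\phi_\ell*\bp,\bs_x\rangle+o(1)=O(\cJ).$$
Likewise $|p(X)-\gamma|\lesssim\cJ$. By the conservation laws and \eqref{balance},
$$P=\sP(\gamma,\sigma)+\int_0^\tau\frac{|\dot\gamma|^2}\sigma+o(1),\qquad\cK=\sK(\gamma,\sigma)+\int_0^\tau|\dot\gamma|^2+o(1).$$
Insert these identities in \eqref{expand}, with $\tilde\eta=w+\bs(X+\cdot)$. By \eqref{shelf}, the terms $\|\bs\|^2$ cancel, and there remains
\begin{gather*}
2\langle Q,w\rangle+\|w\|^2=O(\cJ),\\
\langle Lw,w\rangle+\Big(\|q\|^2-\int_0^\tau|\dot\gamma|^2\Big)=O(\cJ+\cE^{3/2}).
\end{gather*}
The bracket is at least $-C\cJ$ by Proposition \ref{waves}, and $\langle w,Q'\rangle=o(1)$. So \eqref{coercive} gives
$$\|w\|_{H^1}^2+|\langle w,Q\rangle|\lesssim\cJ+\cE^{3/2}.$$
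With Lemma \ref{average} and Proposition \ref{waves}, we get $\cE\lesssim\cJ$ if $\delta_0$ is small. Gronwall's lemma gives $\cE=o(1)$, and the bootstrap interval is all of $[0,T\epsilon^{-2}]$. The limit of $\|q\|^2$ follows from the second identity above. \qed

\section{Convergence to a travelling wave}\label{sec:stab}

In this section $(\gamma,\sigma)$ are modulation parameters, ranging in a compact neighbourhood of $\Sigma\times\{\sigma_*\}$, and dots denote derivatives in $t$. We fix $\beta>0$ with $8\beta<\sqrt\sigma$ on this neighbourhood.

\subsection{Approximate travelling waves}

\begin{prop}\label{profile}
For small $\epsilon$ there are curves $(p^\circ,\eta^\circ)$ in $T\cL$, with $p^\circ(0)=\gamma$, vectors $f\in T_\gamma\cL$ and numbers $\mu$, all smooth in $(\epsilon,\gamma,\sigma)$, with the following properties. Put $v^\circ=p^\circ_x/\epsilon$. Then $\eta^\circ-Q$ and $(v^\circ-\eta^\circ)/\epsilon$ are $O(\epsilon e^{-8\beta|x|})$, together with their derivatives up to any fixed order. On this curve,
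\begin{equation}\label{profeq}
\cK_\eta+\sigma v^\circ=\mu\,\mathcal TQ',\qquad\nabla_x(k_v+\sigma\eta^\circ)-\epsilon k_p=\epsilon\,\phi\,\mathcal Tf,
\end{equation}
where $\mathcal T$ is parallel transport from $\gamma$ along $p^\circ$. Moreover $f=F_0(\gamma,\sigma)+O(\epsilon)$ in $C^1$, and
\begin{equation}\label{mu}
\mu\|Q'\|^2=\epsilon\langle f\phi,Q\rangle+O(\epsilon^2|f|).
\end{equation}
If $f=0$, the curve is an exact travelling wave of speed $\sigma$.
\end{prop}

\begin{proof}
Work in the frame given by $\mathcal T$, and write $v=\eta+\epsilon^2\rho$. Let $H^j_\beta$ be the Sobolev space with weight $\cosh(8\beta x)$. The unknowns are $(\eta,\rho,\mu)\in H_\beta^{j+2}\times H_\beta^{j+1}\times\R$, with $\langle\eta,Q'\rangle=0$. The curve and the frame are recovered from $v$ by an ordinary differential equation, and depend smoothly on $(\epsilon,\gamma,v)$. With $f=-\int k_p$, the system \eqref{profeq} reads
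$$-2\rho+a+\sigma v=\mu Q',\qquad2\rho+g_v+\sigma\eta=\epsilon\int_{-\infty}^x(k_p+f\phi),$$
in $H^j_\beta\times H^{j+1}_\beta$. It is smooth up to $\epsilon=0$. There the second equation determines $\rho$, and the sum of the two equations is
$$2\big(-\eta''+\sigma\eta-3\cQ_\gamma(\eta,\eta)\big)=\mu Q'.$$
This is solved by $(Q,0)$, and the linearization $(\eta,\mu)\mapsto2L\eta-\mu Q'$ is invertible. The implicit function theorem gives the profiles and the expansion of $f$.

Finally, pair the first equation of \eqref{profeq} with $\eta^\circ_x$ and the second with $v^\circ$. The difference of the left sides is $\int\partial_x(k+\sigma\eta\cdot v)=0$. This gives \eqref{mu}. If $f=0$ then $\mu=0$, and \eqref{profeq} is \eqref{hydro} with $\partial_t=-\sigma\partial_x$.
\end{proof}

\subsection{Modulation and orbital stability}
We translate the solution by $X(t)$, and write $\tilde\eta,\tilde v,\tilde q,\tilde u$ for the differences with the profile. We also set $\vartheta=(p-p^\circ)/\epsilon$ and
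$$\tilde e=|\tilde\eta|^2+|\tilde\eta_x|^2+|\tilde q|^2,\qquad\rho_0=\epsilon+\sup_t\Big(\int\tilde e\Big)^{1/2}.$$
As long as $\rho_0$ is small, the implicit function theorem determines $(X,\sigma,\gamma)$ by
\begin{equation}\label{orth}
\langle\tilde u,Q\rangle=\langle\tilde u,Q'\rangle=0,\qquad\Pi_\gamma\int\phi\,(p-p^\circ)=0.
\end{equation}
Indeed, the Jacobian matrix is triangular and invertible at $\epsilon=0$ and $\tilde u=0$. On the support of $\phi$ we have $|\Pi_\gamma^\perp\vartheta|\lesssim\epsilon|\vartheta|$. Since $\vartheta_x=\tilde v$, the last condition in \eqref{orth} gives
\begin{equation}\label{theta}
|\vartheta(x)|\lesssim\int_{|x'|\le|x|+1}|\tilde v|.
\end{equation}

\begin{lem}\label{orbital}
If $\delta$ is small, the decomposition holds for all $t\ge0$, and
$$\rho_0^2+m(p_*)-m(\gamma)+|\sigma-\sigma_*|\lesssim\delta.$$
In particular, $\gamma$ stays in a neighbourhood of $\Sigma$ which shrinks to $\Sigma$ with $\delta$.
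\end{lem}

\begin{proof}
Write $\hat{\sK}(\gamma,\sP)=-c_0m(\gamma)^{4/3}\sP^{5/3}$ for the energy of the soliton as a function of its momentum; recall that $\partial_\sP\hat{\sK}=-\sigma$. Let $\sP_*=\sP(p_*,\sigma_*)$ and $I=\int\tilde e$. The conserved quantities are $P=\sP_*+O(\delta)$ and $\cK=\hat{\sK}(p_*,\sP_*)+O(\delta)$. The first line of \eqref{expand} gives $\sP(\gamma,\sigma)=\sP_*+O(\delta+I)$. The second line and \eqref{coercive} then give
$$cI+\hat{\sK}(\gamma,\sP_*)-\hat{\sK}(p_*,\sP_*)\lesssim\delta+I^{3/2}.$$
Near $\Sigma$, the difference on the left is at least $c(m(p_*)-m(\gamma))\ge0$. A continuity argument concludes.
\end{proof}

Let $\Delta$ denote the value of an expression on the solution minus its value on the profile. From \eqref{hydro}, \eqref{n} and Proposition \ref{profile},
\begin{equation}\label{rem}
\begin{aligned}
\tilde\eta_t&=\dot X\tilde\eta_x+\partial_x\Delta k_v-\epsilon\Delta k_p+\Delta n+\mathcal R_1,\\
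\tilde v_t&=\dot X\tilde v_x+\partial_x(\Delta k_\eta-\partial_x\Delta k_\xi)+\mathcal R_2,
\end{aligned}
\end{equation}
where
$$(\mathcal R_1,\mathcal R_2)=\big((\dot X-\sigma)\partial_x-\dot\sigma\partial_\sigma-\dot\gamma\cdot\partial_\gamma\big)(\eta^\circ,v^\circ)+(\epsilon f\phi,\mu Q'')+O(\epsilon^2|f|e^{-8\beta|x|}).$$
The quantities to be controlled are
$$\cD_j=\int\sech(\beta(x-j))\,\tilde e\,dx\quad(j\in\mathbb Z),\qquad\cA=\int e^{-4\beta|x|}|\tilde\eta|^2\,dx+\epsilon^2|f|^2.$$

\begin{lem}\label{weak}
Let $\Lambda=\cD_0^{1/2}+\epsilon|f|$ and $w=\Pi_\gamma\tilde u$. Then $|\dot X-\sigma|+|\dot\sigma|+|\dot\gamma|\lesssim\Lambda$, and
\begin{gather}
\dot\gamma=-2\Pi_\gamma\int\phi\,\tilde q+O(\epsilon\Lambda),\qquad\epsilon^2\tilde q_t+4\tilde q_x=O(\epsilon\Lambda),\label{gq}\\
w_t=\partial_xLw+(\dot X-\sigma)Q'-\dot\sigma\partial_\sigma Q-\Pi_\gamma(\dot\gamma\cdot\partial_\gamma Q)+\tfrac12(\epsilon f\phi+\mu Q'')+O(\rho_0\Lambda).\label{weq}
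\end{gather}
The errors in the two partial differential equations are understood against test functions whose derivatives of order at most three are bounded by $e^{-2\beta|x|}$.
\end{lem}

\begin{proof}
First include $|\dot X-\sigma|+|\dot\sigma|+|\dot\gamma|$ in $\Lambda$. Differentiating the last condition in \eqref{orth} and using \eqref{pu} gives the formula for $\dot\gamma$. The difference of the two equations \eqref{rem} gives the equation for $\tilde q$.

In their sum, the singular terms cancel. The part of $\frac12\Delta(a+g_v)$ which is linear in the remainder is $-w_{xx}-6\cQ_\gamma(Q,w)+O(\epsilon\Lambda)$. Indeed $\tilde v-\tilde\eta=\epsilon\tilde q$ and $p-p^\circ=\epsilon\vartheta$; also, since $\eta$ and $\eta^\circ$ are tangent at $p$ and $p^\circ$,
\begin{equation}\label{normal}
|\Pi_\gamma^\perp\tilde\eta|\lesssim\epsilon\langle x\rangle^{1/2}|\tilde\eta|+\epsilon|\vartheta|e^{-8\beta|x|}.
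\end{equation}
The nonlinear part is $O(\cD_0)=O(\rho_0\Lambda)$. For the multiplier we write
$$\Pi_\gamma\Delta n=\Pi_\gamma\Pi_p^\perp\Delta n+\Pi_\gamma(\Delta\Pi^\perp)n^\circ,$$
with $n^\circ$ the value of $n$ on the profile. Both terms are $O(\epsilon\Lambda)$ by \eqref{n} and \eqref{theta}. This proves \eqref{weq}. Testing it against $Q$ and $Q'$, and using \eqref{orth}, bounds $\dot X-\sigma$ and $\dot\sigma$. For small $\rho_0$, the derivatives of the parameters can then be removed from $\Lambda$.
\end{proof}

\subsection{The local momentum estimate}

\begin{prop}\label{local}
For all $T>0$ and $j\in\mathbb Z$,
$$\int_0^T\cD_j\,dt\lesssim1+e^{-\beta|j|}\int_0^T\cA\,dt.$$
Moreover $\big|\frac d{dt}\int\tilde\eta\cdot\tilde v\big|\lesssim\cA+\cD_0$.
\end{prop}

\begin{proof}
\underline{Step 1: an identity.}
Let $Y=(p,\eta,v,\eta_x)$, let $Y^\circ$ be its value on the profile, and set
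$$\tilde k=\Delta k-Dk(Y^\circ)\Delta Y,\qquad\mathcal N=\Delta Dk-D^2k(Y^\circ)\Delta Y.$$
Then $\partial_x\tilde k=\Delta Dk\cdot\partial_x\Delta Y+Y^\circ_x\cdot\mathcal N$. For a smooth bounded weight $\Psi$, \eqref{rem} therefore gives
\begin{equation}\label{ident}
\begin{aligned}
\frac d{dt}\int\Psi\,\tilde\eta\cdot\tilde v={}&-\int\Psi'\big(\dot X\tilde\eta\cdot\tilde v+\tilde v\cdot\Delta k_v+\tilde\eta\cdot\Delta k_\eta+2\tilde\eta_x\cdot\Delta k_\xi-\tilde k\big)\\
&-\int\Psi''\,\tilde\eta\cdot\Delta k_\xi+\int\Psi\big(Y^\circ_x\cdot\mathcal N+\tilde v\cdot\Delta n+\tilde v\cdot\mathcal R_1+\tilde\eta\cdot\mathcal R_2\big).
\end{aligned}
\end{equation}
We take $\Psi(x)=\int_0^x\sech(\beta(x'-j))\,dx'$. Then $|\Psi''|\le\beta\Psi'$ and
$$|\Psi|+|\Psi'|+|\Psi''|\lesssim e^{-\beta|j|}e^{\beta|x|}.$$
Call a term \emph{harmless} if it is $O\big(e^{-7\beta|x|}(|\tilde\eta|^2+\epsilon\tilde e+\epsilon|\vartheta|^2)\big)$. By \eqref{theta}, such a term contributes $O(e^{-\beta|j|}(\cA+\epsilon\cD_0))$ to \eqref{ident}.

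\step{Step 2: the three parts of $k$.}
We use \eqref{k}. The part $|q|^2$ is quadratic. It contributes $|\tilde q|^2$ to the first bracket, and nothing else.

The part $|\Pi\xi|^2$ contributes $3|\Pi\tilde\eta_x|^2$ to the first bracket, and $2\tilde\eta\cdot\Pi\tilde\eta_x$ to the term in $\Psi''$. Each of its other contributions contains a decaying factor from the profile, and a factor $\epsilon$ from $\Delta p=\epsilon\vartheta$ or from $p^\circ_x$. They are harmless. Since $\Pi^\perp\eta_x=\epsilon\,\sh(v,\eta)$, we also have $|\Pi^\perp\tilde\eta_x|^2\lesssim\epsilon^2\tilde e$ up to a harmless term.

For the part $g$, the terms without a factor from the profile are $O(|\tilde\eta|\tilde e)=O(\rho_0\tilde e)$, and are multiplied by $\Psi'$ or $\Psi''$. The other terms are harmless, because $|\tilde v|^2\lesssim|\tilde\eta|^2+\epsilon^2\tilde e$ and because $\xi$ appears only in $\epsilon g_1$.

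\step{Step 3: the multiplier and the modulation.}
Since $v\cdot n=v^\circ\cdot n^\circ=0$,
$$\tilde v\cdot\Delta n=-\Pi_p^\perp v^\circ\cdot\Delta n+(\Delta\Pi^\perp)\tilde v\cdot n^\circ.$$
The last term is harmless. The vector $\Pi_p^\perp v^\circ=(\Delta\Pi^\perp)v^\circ$ is $O(\epsilon|\vartheta|e^{-8\beta|x|})$, and its derivative is $O(\epsilon(|\vartheta|+|\tilde v|)e^{-8\beta|x|})$. By \eqref{n},
$$|\Delta n_1|+|\Delta n_2|\lesssim\tilde e^{1/2}+\tilde e+\epsilon|\vartheta|.$$
We integrate by parts the term containing $\partial_x\Delta n_2$, and use $|\vartheta|\lesssim\langle x\rangle^{1/2}$. Only harmless terms remain. Finally, by Lemma \ref{weak}, $\mathcal R_1$ and $\mathcal R_2$ contribute $O(e^{-\beta|j|}\Lambda(\cA+\epsilon^2\cD_0)^{1/2})$.

\step{Step 4: conclusion.}
As $\dot X=\sigma+O(\rho_0)$ and $\beta^2<\sigma$, the main terms are coercive:
$$\frac d{dt}\int\Psi\,\tilde\eta\cdot\tilde v+c\,\cD_j\lesssim e^{-\beta|j|}\big(\cA+\epsilon\cD_0+\cA^{1/2}\cD_0^{1/2}\big).$$
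Integrate in time, first for $j=0$, where $\cD_0$ is absorbed, and then for any $j$. The last assertion is \eqref{ident} with $\Psi=1$.
\end{proof}

\subsection{Integrability in time}

\begin{prop}\label{integrable}
If $\delta$ is small enough, then $\int_0^\infty(\cA+\cD_0)\,dt<\infty$.
\end{prop}

\begin{proof}
By Proposition \ref{local}, it suffices to treat $\cA$. Suppose that $\int_0^\infty\cA=\infty$ for a sequence of solutions, indexed by $J$, along which $\delta\to0$. Then $\epsilon$ and $\rho_0$ tend to zero. Fix $0<\theta<\beta/(\beta+2\sqrt{\sigma_*})$.

\step{Step 1: choice of a time window.}
For the $J$-th solution, put
$$\mathsf a_l=\int_l^{l+1}\cA\,dt,\qquad\mathsf b_l=\int_l^{l+1}\Big(\cA+\sum_{|j|\le J}e^{\beta|j|/2}\cD_j\Big)dt.$$
Proposition \ref{local} gives $\sum_{l<T}\mathsf b_l\le C_J+C\sum_{l<T}\mathsf a_l$, with $C$ independent of $J$. The $\mathsf a_l$ are bounded and their sum diverges. So for large $T$,
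$$\sum_{J\le l<T-J}\ \sum_{|l'|\le J}\langle l'\rangle^{-1-\theta}\mathsf b_{l+l'}\le C'\sum_{J\le l<T-J}\mathsf a_l,$$
with $C'$ independent of $J$. Hence there is $l\ge J$ such that
\begin{equation}\label{window}
\mathsf a_l>0,\qquad\sum_{|l'|\le J}\langle l'\rangle^{-1-\theta}\mathsf b_{l+l'}\le C'\mathsf a_l.
\end{equation}
We translate time by $l$, and divide $\tilde\eta$, $\tilde q$, $w$, $\epsilon f$, $\mu$, $\dot X-\sigma$, $\dot\sigma$ and $\dot\gamma$ by $\sqrt{\mathsf a_l}$.

\step{Step 2: passage to the limit.}
By \eqref{window}, these normalized quantities are bounded in $L^2_{loc}$, and so is $\tilde\eta_x$. We extract weak limits. The parameters $(\gamma,\sigma)$ converge locally uniformly to a constant, whose second component is $\sigma_*$.

By \eqref{normal}, the normalized $\tilde\eta-w$ tends to zero in $L^2_{loc}$. By \eqref{weq} and the Aubin-Lions lemma, the normalized $\tilde\eta$ converges strongly in $L^2_{loc}$. Its limit, still called $w$, is orthogonal to $Q$ and $Q'$ and satisfies
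\begin{equation}\label{growth}
\iint\langle t\rangle^{-1-\theta}e^{\beta|x|/2}\big(|w|^2+|w_x|^2\big)\,dx\,dt<\infty.
\end{equation}
Since $|\epsilon\dot f|\lesssim\epsilon\Lambda$, the normalized $\epsilon f$ converges locally uniformly to a constant $f_\infty$. The tails of the integral in $\cA$ are controlled by $\cD_0$. Therefore
\begin{equation}\label{nontrivial}
\int_0^1\!\!\int e^{-4\beta|x|}|w|^2\,dx\,dt+|f_\infty|^2=1.
\end{equation}
By \eqref{gq}, the limit of $\tilde q$ does not depend on $x$. It decays by \eqref{window}, so it vanishes. Hence so does the limit of $\dot\gamma$, and \eqref{weq} becomes
$$w_t=\partial_xLw+\omega_1(t)Q'+\omega_2(t)\partial_\sigma Q+\tfrac12(f_\infty\phi+\mu_\infty Q''),\qquad\mu_\infty\|Q'\|^2=\langle f_\infty\phi,Q\rangle.$$

\step{Step 3: the force vanishes.}
Pair this equation with $Q$. As $LQ'=0$, the formula for $\mu_\infty$ gives $\omega_2=0$. Integrating in $x$, we then find
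$$\frac d{dt}\int w\,dx=\frac{f_\infty}2.$$
Linear growth in time is incompatible with \eqref{growth}. So $f_\infty=0$ and $\mu_\infty=0$. Lemma \ref{liouville} below now gives $w=0$, which contradicts \eqref{nontrivial}.
\end{proof}

\subsection{Proof of Theorem \ref{stab}}
Here $\epsilon$ is fixed. The function $f(\gamma(t),\sigma(t))$ is Lipschitz and square integrable, so it tends to zero. By \eqref{rem}, the same holds for the pairings of $\tilde\eta$ and $\tilde v$ with test functions. Thus $\tilde\eta\rightharpoonup0$ in $H^1$ and $\tilde v\rightharpoonup0$ in $L^2$. By \eqref{orth}, $p-p^\circ\to0$ locally uniformly.

By Propositions \ref{local} and \ref{integrable}, $\int\tilde\eta\cdot\tilde v$ has a limit. As $P$ is conserved, the momentum $P^\circ(\gamma,\sigma)=\int\eta^\circ\cdot v^\circ$ of the profile has a limit too. All limit points of $(\gamma,\sigma)$ therefore satisfy $f=0$ and have the same momentum. By Proposition \ref{profile}, they define the set $\mathcal W$.

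If $p_*$ is a nondegenerate maximum, the differential of $(F_0,\sP)$ at $(p_*,\sigma_*)$ is triangular and invertible. The map $(f,P^\circ)$ is $O(\epsilon)$ close to $(F_0,\sP)$ in $C^1$, so it is injective on a fixed neighbourhood of this point. Hence $(\gamma,\sigma)$ converges. Since $\dot X-\sigma\in L^2(0,\infty)$, the ratio $X(t)/t$ tends to the limit of $\sigma$. \qed

\subsection{Proof of Corollary \ref{ground}}
Consider a sequence of solutions satisfying the hypothesis with $\delta\to0$, and choose $\epsilon=\mathcal P^{1/3}$. Then $P=1$, and by \eqref{PK} the hypothesis reads $\cK\le(1-\delta)\sK_*$, where $\sK_*<0$ is the energy of the scalar soliton with $m=m_*$ and momentum one. In particular \eqref{apriori} holds. At $t=0$,
$$\cK=\|q\|^2+\|\eta_x\|^2-2\int\Phi_p(\eta)+O(\epsilon)\ \ge\ \big\||\eta|_x\big\|^2-2m_*\int|\eta|^3+O(\epsilon).$$
The minimum of $\int\psi_x^2-2m_*\psi^3$ under the constraint $\|\psi\|=1$ is $\sK_*$, and every minimizing sequence converges in $H^1$ to the soliton, up to translations and subsequences \cite{Albert}. This applies to $|\eta|$. It follows that
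$$\|q\|\to0,\qquad\|\eta_x\|-\big\||\eta|_x\big\|\to0,\qquad\int m_*|\eta|^3-\Phi_p(\eta)\to0.$$
After translation and extraction, $p$ tends locally uniformly to a point $p_*$, and $\eta$ converges weakly in $H^1$ and strongly in $L^2$. The second limit above shows that the convergence is strong in $H^1$, and that the limit has a constant direction $z$. The third one gives $\Phi_{p_*}(z)=m_*$.

There are finitely many such pairs $(p_*,z)$. Each is nondegenerate, so \eqref{H2} holds near $p_*$, and $p_*$ is a nondegenerate maximum of $m$. We have shown that $d_0(p_*,\sigma_*)\to0$, where $\sP(p_*,\sigma_*)=1$. Theorem \ref{stab} therefore applies to all late terms of the subsequence, which proves the corollary by contradiction. \qed

\section{Rigidity for the linearized KdV system}\label{sec:lin}

In the direction $\bz$, the next lemma is a variant of the linear Liouville theorem of Martel \cite{Martel}, and we use his virial identity for the dual variable. Two such identities together cover all the transverse directions.

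\begin{lem}\label{liouville}
Let $\beta>0$ and $0<\theta<\alpha:=\beta/(\beta+2\sqrt\sigma)$. Suppose that $w$ satisfies \eqref{growth}, is orthogonal to $Q$ and $Q'$, and solves $w_t=\partial_xLw+\omega(t)Q'$ on $\R^2$. Then $w=0$.
\end{lem}

\begin{proof}
By orthogonality, $\omega$ is a bounded linear functional of $w$. Mollifying in time preserves the hypotheses. The equation then expresses $w_{xxx}$ in terms of $w_t$, $w_x$ and $w$, so that all derivatives of $w$ satisfy \eqref{growth}. We rescale to $\sigma=4$ and treat each component separately. Its operator is $L_\nu=-\partial_x^2+4-12\nu\sech^2x$, as in \eqref{Lnu}.

\step{Step 1: virial identities.}
If $\nu\le0$, put $\psi=w$ and $\chi=\psi\sech x$. Integration by parts gives
$$\frac d{dt}\int\psi^2\tanh x=-3\int\chi_x^2+\big(1-4\nu(2-\sech^2x)\big)\chi^2\le-3\|\chi\|^2.$$
If $0<\nu\le1$, put $\psi=L_\nu w$ and $\chi=\psi\sech x$. Since $LQ'=0$, we have $\psi_t=L_\nu\psi_x$. This gives
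$$\frac d{dt}\int\psi^2\tanh x=-3(1-\nu)\int(\chi_x^2+\chi^2)-3\nu\int\chi_x^2+(9-12\sech^2x)\chi^2.$$
The last quadratic form is nonnegative, with a spectral gap above its kernel $\R\sech^3x$. When $\nu=1$, we have $\langle\psi,\partial_\sigma Q\rangle=-\langle w,Q\rangle=0$, whereas $\langle Q,\partial_\sigma Q\rangle\ne0$. So the form is coercive on the functions $\chi$ that occur. In every case, $I(t)=\int\psi^2\tanh x$ satisfies
$$I'(t)\le-c\int\psi^2\sech^2x.$$

\step{Step 2: conclusion.}
Let $M(T)=\int_{-2T}^{2T}\|\psi\|^2dt$. By \eqref{growth}, $M(T)\lesssim T^{1+\theta}$. Since $I$ is monotone,
\begin{equation}\label{last}
c\int_{-T}^T\!\int\psi^2\sech^2x\le I(-T)-I(T)\le\frac{M(T)}T.
\end{equation}
The left side is thus $O(T^\theta)$. H\"older's inequality between this bound and \eqref{growth} gives
$$M(T)\lesssim T^{\alpha\theta+(1-\alpha)(1+\theta)}=T^{1+\theta-\alpha}.$$
As $\theta<\alpha$, letting $T\to\infty$ in \eqref{last} shows that $\psi=0$. For $\nu<\frac12$ the operator $L_\nu$ is injective, so $w=0$. For $\nu=1$, $w$ is a multiple of $Q'$, and it vanishes by orthogonality.
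\end{proof}

\end{document}
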